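\documentclass[a4paper,12pt]{amsart}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{SL(2,\RR)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\title[Subshifts of zero entropy]{Subshifts of zero entropy, uniformity of cocycles and spectra of measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

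\begin{abstract}
We show that, over any uniquely ergodic subshift of zero entropy, almost every locally constant $\SL$-cocycle is uniform, and Jacobi cocycles are uniform outside a set of energies of Hausdorff dimension zero. We prove Cantor spectrum of Lebesgue measure zero for aperiodic Jacobi operators over every minimal subshift of zero entropy with at most countably many ergodic measures. This covers all minimal subshifts of linear complexity, and the method also applies to step potentials over minimal torus translations in any dimension. Neither the entropy condition nor the countability condition can be dropped: spectrum of positive measure occurs for strictly ergodic subshifts of arbitrarily small entropy, and for minimal subshifts below any superlinear complexity bound.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(\Omega,T)$ be a subshift over a finite alphabet. A continuous map $A:\Omega\to\SL$ generates the products
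\[
A(n,\omega)=A(T^{n-1}\omega)\cdots A(\omega),
\]
and it is called \emph{uniform} if $\frac1n\log\|A(n,\omega)\|$ converges to a constant uniformly in $\omega$. Unique ergodicity does not guarantee this \cite{Wal,Fur}. The property matters in spectral theory because of an argument of Lenz \cite{Len}, extended to Jacobi operators in \cite{BP}. If the transfer matrices of an aperiodic, finitely valued operator are uniform at every energy, then the Lyapunov exponent vanishes on the spectrum, and the spectrum has Lebesgue measure zero by a theorem of Kotani \cite{Kot}.

Two general conditions are known to make all locally constant cocycles uniform. One is Boshernitzan's condition, treated by Damanik and Lenz \cite{DL1,DL2}. The other is the leading sequence condition (LSC) of Grigorchuk, Lenz, Nagnibeda and Sell \cite{GLNS}, who extended work of Liu and Qu \cite{LQ} on simple Toeplitz subshifts. Both conditions imply unique ergodicity, and both force the number $p(n)$ of words of length $n$ to satisfy $\liminf p(n)/n<\infty$. They leave out some codings of circle rotations, and zero measure spectrum for all such codings is Problem~8 in the survey \cite{Dam}. For almost every translation of the two-dimensional torus, Chaika, Damanik, Fillman and Gohlke \cite{CDFG} found special codings with Boshernitzan's condition, and they asked about higher dimensions.

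Simon's subshift conjecture \cite[Conjecture 12.8.2]{Sim}, in its Schr\"odinger version, predicted zero measure spectrum for every aperiodic minimal subshift. Avila, Damanik and Zhang \cite{ADZ} disproved it. They also showed that the density of states is singular under polynomial bounds on complexity and transitivity, which is a weaker conclusion than zero measure spectrum. Zhiyuan Zhang \cite{Zha} obtained counterexamples with $p(n)\le Cn^{1+\varepsilon}$.

Our first main result, Theorem~\ref{t:uniform}, replaces (LSC) by zero entropy. Over every uniquely ergodic subshift of zero entropy, the Jacobi cocycle is uniform for all energies outside a set of Hausdorff dimension zero, and almost every locally constant cocycle is uniform. In contrast to \cite[Theorem 2.5]{GLNS} there is an exceptional set, and in this generality it cannot be avoided (Remark~\ref{r:exception}). It does no harm to the spectral conclusion, which is our second main result (Theorem~\ref{t:spectrum}):

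\begin{quote}\itshape
Over a minimal subshift of zero entropy with at most countably many ergodic measures, every Jacobi operator with aperiodic locally constant coefficients has Cantor spectrum of Lebesgue measure zero.
\end{quote}

In particular, the Schr\"odinger version of Simon's conjecture is true for all strictly ergodic subshifts of zero entropy. The theorem contains \cite[Theorem 3.2]{GLNS} and the zero measure results under Boshernitzan's condition. It applies to all minimal subshifts with $\liminf p(n)/n<\infty$, uniquely ergodic or not. We also obtain zero measure spectrum for all non-constant step potentials over all minimal torus translations, which answers the questions from \cite{Dam} and \cite{CDFG} mentioned above.

The hypotheses are sharp in two ways. Theorem~\ref{t:entropy} gives strictly ergodic subshifts of arbitrarily small positive entropy with spectrum of positive measure. We are not aware of an earlier strictly ergodic example of any entropy. Theorem~\ref{t:complexity} gives minimal examples below any prescribed superlinear complexity bound. Thus zero entropy is the exact threshold among strictly ergodic subshifts, and linear complexity is the exact threshold among minimal ones.

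We briefly describe the method. Transfer matrices can grow too slowly along a word only if the finite Jacobi matrix of that word has too many eigenvalues very close to the energy. Excluding such energies is a familiar strategy, used for subshifts in \cite{ADZ,Zha}. However, a union bound over all words of each length loses an amount at every scale, and zero entropy does not make these losses summable. We instead form one partition function over all words, in which each word is weighted by its eigenvalues near the energy, and we reveal the energy one block of binary digits at a time. For most choices of the next block, the partition function at most doubles. The entropy then enters only once, at the initial scale.

Section~\ref{s:background} fixes notation and lists the known results that we use. Section~\ref{s:main} contains the eigenvalue estimate. Its consequences for cocycles and for spectra are drawn in Sections~\ref{s:uniform} and~\ref{s:spectral}. The two families of counterexamples are built in Sections~\ref{s:complexity} and~\ref{s:entropy}.

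\section{Background on subshifts and Jacobi cocycles}\label{s:background}

This section introduces the operators and collects four standard facts about them.

\bigskip

A \emph{subshift} over a finite set $\cA$ is a non-empty closed set $\Omega\subset\cA^\ZZ$ with $T\Omega=\Omega$, where $(T\omega)(n)=\omega(n+1)$. We write $\cW$ for the set of finite words occurring in elements of $\Omega$, the empty word included, and $p(n)$ for the number of those of length $n$. The \emph{entropy} is
\[
h=\lim_{n\to\infty}\tfrac1n\log p(n)=\inf_{n\ge1}\tfrac1n\log p(n).
\]
A subshift is \emph{strictly ergodic} if it is minimal and uniquely ergodic. The symbol $|\cdot|$ is used both for the length of a word and for Lebesgue measure.

Let $f:\Omega\to(0,\infty)$ and $g:\Omega\to\RR$ be locally constant. As in \cite{GLNS}, we consider on $\ell^2(\ZZ)$ the \emph{Jacobi operators}
\[
(H_\omega u)(n)=f(T^n\omega)u(n-1)+f(T^{n+1}\omega)u(n+1)+g(T^n\omega)u(n)
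\]
and, for $E\in\RR$, the \emph{Jacobi cocycle}
\[
M^E(\omega)=\begin{pmatrix}\frac{E-g(T\omega)}{f(T^2\omega)}&\frac{-1}{f(T^2\omega)}\\ f(T^2\omega)&0\end{pmatrix}.
\]
We put $\Sigma=\bigcup_{\omega\in\Omega}\sigma(H_\omega)$. If $\Omega$ is minimal, then $\Sigma=\sigma(H_\omega)$ for every $\omega$. We call $\omega$ \emph{$(f,g)$-periodic} if the sequence $n\mapsto(f,g)(T^n\omega)$ is periodic. Positivity of $f$ is only a normalization, since signs can be removed by a diagonal unitary. For $f$ of variable sign, periodicity must accordingly be understood as periodicity of $(|f|,g)$.

After passing to a higher block presentation of $\Omega$, we may and do assume that $f$ and $g$ depend only on $\omega(0)$. The restriction of $H_\omega$ to $\ell^2(\{1,\dots,n\})$ then depends only on the word $w=\omega(1)\ldots\omega(n)$, and we denote it by $J_w$. The upper left entry of $M^E(n,\omega)$ is $\det(E-J_w)/\prod_{j=2}^{n+1}f(T^j\omega)$. Hence
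\begin{equation}\label{e:det}
\log\|M^E(n,\omega)\|\ge\log|\det(E-J_w)|-\sum_{j=2}^{n+1}\log f(T^j\omega).
\end{equation}

Let $(e_j)$ be the standard basis of $\ell^2(\ZZ)$. For an invariant probability measure $\nu$, the Lyapunov exponent $L_\nu$ and the density of states $k_\nu$ are given by
\[
L_\nu(E)=\lim_{n\to\infty}\frac1n\int\log\|M^E(n,\omega)\|\,d\nu,\qquad
\int\varphi\,dk_\nu=\int\langle e_0,\varphi(H_\omega)e_0\rangle\,d\nu .
\]
Both are averages of the corresponding quantities over the ergodic components of $\nu$. We also set
\[
\Lambda_-(E)=\liminf_{n\to\infty}\min_{\omega}\frac{\log\|M^E(n,\omega)\|}{n},\qquad
\Lambda_+(E)=\limsup_{n\to\infty}\max_{\omega}\frac{\log\|M^E(n,\omega)\|}{n}.
\]
So $M^E$ is uniform if and only if $\Lambda_-(E)=\Lambda_+(E)$. We will use the following results.

\begin{itemize}
\item[(F1)] \emph{Thouless formula} \cite[Chapter 5]{Tes}. For every invariant $\nu$ and every $E$,
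\[
L_\nu(E)=\int\log|E-x|\,dk_\nu(x)-\int\log f\,d\nu .
\]
\item[(F2)] \emph{Uniform upper bound} \cite{Fur}. If $\mu$ is the only invariant probability measure, then $\Lambda_+(E)\le L_\mu(E)$.
\item[(F3)] \emph{Johnson's theorem} \cite{Joh}. If $\Lambda_-(E)>0$, then $E\notin\Sigma$. Indeed, uniform exponential growth yields an invariant splitting into uniformly contracted and expanded directions \cite[Proposition 2.1]{ABY}. The corresponding solutions give an exponentially decaying kernel for $(H_\omega-E)^{-1}$.
\item[(F4)] \emph{Kotani's theorem} (\cite{Kot}; see \cite{Rem,BP} for Jacobi operators). If $\mu$ is ergodic and the $(f,g)$-periodic points form a $\mu$-null set, then $\{E:L_\mu(E)=0\}$ has Lebesgue measure zero.
\end{itemize}

\section{Eigenvalues near a fixed energy and the main (technical) result}\label{s:main}

Here we bound, for most energies $E$ and for all long words $w$ at once, the effect on $\det(E-J_w)$ of the eigenvalues close to $E$. The subshift is arbitrary in this section.

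\bigskip

For $\rho>0$ put
\[
\Delta_\rho(w,E)=\sum_{\lambda\in\sigma(J_w)}\log^+\frac{\rho}{|E-\lambda|},\qquad
\delta(E)=\inf_{\rho>0}\ \limsup_{n\to\infty}\ \max_{w\in\cW,\,|w|=n}\frac{\Delta_\rho(w,E)}{n}.
\]
These quantities take values in $[0,\infty]$. The eigenvalues of $J_w$ are simple. Let $N_w(I)$ be the number of them in an interval $I$, with $N_w(I)=0$ for the empty word.

\begin{lemma}\label{l:cut}
Let $I$ be an interval.
\begin{itemize}
\item[(a)] If $xy\in\cW$, then $|N_{xy}(I)-N_x(I)-N_y(I)|\le2$.
\item[(b)] Every $w\in\cW$ can be written as $w=x_1\cdots x_my$ with $m\ge0$, with $N_{x_i}(I)=1$ for all $i$, and with $N_w(I)\le3m$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The matrix $J_{xy}-J_x\oplus J_y$ has rank at most two. A self-adjoint perturbation of rank one changes the number of eigenvalues in an interval by at most one.

(b) Let $x_1$ be the shortest prefix of $w$ with $N_{x_1}(I)\ge1$, if there is one. Deleting its last letter leaves no eigenvalue in $I$, so $N_{x_1}(I)=1$ by Cauchy interlacing. Remove $x_1$ and repeat. The process ends with a possibly empty word $y$ satisfying $N_y(I)=0$. There are at most $m$ cuts, so (a) gives $N_w(I)\le m+2m$.
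\end{proof}

\begin{theorem}[Main technical result]\label{t:technical}
Let $(\Omega,T)$ be a subshift of entropy $h$ and let $0<\alpha\le1$. Then
\[
\delta(E)\le 33\,h/\alpha^2
\]
for all $E$ outside a set of $\alpha$-dimensional Hausdorff measure zero. In particular, if $h=0$, then $\{E:\delta(E)>0\}$ has Hausdorff dimension zero.
\end{theorem}

\begin{proof}
It suffices to consider $E\in[-b,b)$ for a fixed $b\in\NN$. Fix $P>h$, so that
\[
Z_0:=\sum_{w\in\cW}e^{-P|w|}<\infty .
\]
Put
\[
K=\lceil2/\alpha\rceil,\qquad s=\alpha/11,\qquad r_j=2^{-K^j},\qquad t_j=\log(1/r_j).
\]
Then $2\le K\le3/\alpha$ and $t_{j+1}=Kt_j$. Let $\cD_j$ be the partition of $[-b,b)$ into half-open dyadic intervals of length $r_j$. For $D\in\cD_j$, let $D^*$ be the concentric half-open interval of length $3r_j$. For $i\le j$, let $D_i$ be the element of $\cD_i$ containing $D$.

Fix an initial level $q\ge1$. For $j\ge q$ and $D\in\cD_j$ define
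\[
S_D(w)=\sum_{i=q+1}^jt_i\,N_w(D_i^*),\qquad P_j=P+\sum_{i=q+1}^j2^{-i},\qquad
Z(D)=\sum_{w\in\cW}e^{sS_D(w)-P_j|w|}.
\]
Call $D\in\cD_j$ \emph{tame} if $Z(D)\le2^{j-q}Z_0$. All elements of $\cD_q$ are tame.

\smallskip

\textit{Step 1: For $j>q$, a tame interval $C\in\cD_{j-1}$ contains at most $6\cdot4^jZ_0e^{5st_j}$ elements of $\cD_j$ that are not tame.}
For $D\in\cD_j$ with $D\subset C$, put
\[
R(D)=\sum_{x\in\cW:\ N_x(D^*)\ge1}e^{sS_C(x)-P_j|x|}.
\]
The matrix $J_x$ has $|x|$ eigenvalues, and each lies in $D^*$ for at most three intervals $D$. Since $P_j=P_{j-1}+2^{-j}$ and $|x|e^{-2^{-j}|x|}\le2^j$, we get
\[
\sum_{D\subset C}R(D)\le\sum_{x\in\cW}3|x|e^{-2^{-j}|x|}\,e^{sS_C(x)-P_{j-1}|x|}\le3\cdot2^jZ(C)\le3\cdot4^jZ_0 .
\]
Hence, with at most $6\cdot4^jZ_0e^{5st_j}$ exceptions, the intervals $D\subset C$ satisfy
\begin{equation}\label{e:R}
e^{5st_j}R(D)\le\tfrac12 .
\end{equation}

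We show that \eqref{e:R} implies that $D$ is tame. Decompose each $w\in\cW$ as $x_1\cdots x_my$ by Lemma~\ref{l:cut}(b) with $I=D^*$. By Lemma~\ref{l:cut}(a), one cut changes $S_C$ by at most $2\sum_{i<j}t_i\le4t_{j-1}\le2t_j$. Therefore
\[
S_D(w)=S_C(w)+t_jN_w(D^*)\le\sum_{i=1}^mS_C(x_i)+S_C(y)+5mt_j .
\]
All pieces belong to $\cW$, and they determine $w$. Summing over all possible pieces gives
\[
Z(D)\le\sum_{m\ge0}\bigl(e^{5st_j}R(D)\bigr)^m\sum_{y\in\cW}e^{sS_C(y)-P_j|y|}\le2Z(C).
\]
So $D$ is tame.

\smallskip

\textit{Step 2: The exceptional set.}
Let $B_q$ be the union, over all $j>q$, of those $D\in\cD_j$ that are not tame while $D_{j-1}$ is tame. The partition $\cD_{j-1}$ has $2be^{t_j/K}$ elements, and $1/K+5s-\alpha\le-\alpha/22$. By Step~1, the $\alpha$-th powers of the lengths of the intervals forming $B_q$ sum to at most
\[
12\,bZ_0\sum_{j>q}4^je^{-\alpha t_j/22}.
\]
This tends to zero as $q\to\infty$. Hence $B=\bigcup_{q_0}\bigcap_{q\ge q_0}B_q$ has $\alpha$-dimensional Hausdorff measure zero.

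\smallskip

\textit{Step 3: The bound outside $B$.}
Let $E\in[-b,b)\setminus B$. There are arbitrarily large $q$ with $E\notin B_q$. Fix one, and let $D_j$ now denote the element of $\cD_j$ containing $E$. Then $D_j$ is tame for all $j\ge q$. Keeping a single term of $Z(D_j)$, we obtain
\begin{equation}\label{e:S}
s\sum_{i=q+1}^jt_iN_w(D_i^*)\le(P+2^{-q})\,n+j\log2+\log Z_0
\end{equation}
for all $j>q$ and all $w\in\cW$ of length $n$.

If $N_w(D_j^*)\ge1$, then the left side of \eqref{e:S} is at least $sK^j\log2$. This forces $j\le j(n)$, where $j(n)=O(\log n)$ does not depend on $w$. In particular, $E$ is not an eigenvalue of $J_w$. Applying \eqref{e:S} with $j=j(n)$ gives
\[
\sum_{i>q}t_iN_w(D_i^*)\le\frac{P+2^{-q}}{s}\,n+O(\log n)
\]
uniformly in $w$.

Take $\rho=r_{q+1}$. An eigenvalue $\lambda$ with $|E-\lambda|\le\rho$ satisfies $r_{i+1}<|E-\lambda|\le r_i$ for some $i>q$. It then lies in $D_i^*$ and contributes at most $t_{i+1}=Kt_i$ to $\Delta_\rho(w,E)$. Thus $\delta(E)\le K(P+2^{-q})/s$. As $q$ can be taken arbitrarily large, $\delta(E)\le KP/s\le33P/\alpha^2$. Letting $P$ decrease to $h$ along a sequence completes the proof.
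\end{proof}

We make no claim that the factor $33/\alpha^2$ is optimal.

\section{Uniformity of cocycles over subshifts of zero entropy}\label{s:uniform}

We now convert the estimate of the previous section into a lower bound for the growth of transfer matrices, and we deduce uniformity.

\bigskip

\begin{prop}\label{p:lower}
For every subshift and every $E\in\RR$ there is an ergodic measure $\mu$ with
\[
L_\mu(E)\le\Lambda_-(E)+\delta(E).
\]
\end{prop}

\begin{proof}
We may assume $\delta(E)<\infty$. Choose $n_k\to\infty$ and $\omega_k\in\Omega$ with
\[
\frac1{n_k}\log\|M^E(n_k,\omega_k)\|\to\Lambda_-(E).
\]
After passing to a subsequence, the uniform distributions on the orbit segments $T\omega_k,\dots,T^{n_k}\omega_k$ converge weakly to an invariant measure $\nu$. Let $w_k=\omega_k(1)\ldots\omega_k(n_k)$. For a polynomial $\varphi$, the $j$-th diagonal entry of $\varphi(J_{w_k})$ equals $\langle e_0,\varphi(H_{T^j\omega_k})e_0\rangle$ for all but boundedly many $j$. Therefore
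\[
\frac1{n_k}\tr\varphi(J_{w_k})\to\int\varphi\,dk_\nu ,
\]
and by uniform approximation this holds for all continuous $\varphi$.

For $\varphi_\rho(x)=\log\max\{|E-x|,\rho\}$ we have
\[
\log|\det(E-J_w)|=\tr\varphi_\rho(J_w)-\Delta_\rho(w,E).
\]
Using \eqref{e:det}, then $\varphi_\rho(x)\ge\log|E-x|$, and then (F1), we find
\begin{align*}
\Lambda_-(E)&\ge\int\varphi_\rho\,dk_\nu-\int\log f\,d\nu-\limsup_{k\to\infty}\frac{\Delta_\rho(w_k,E)}{n_k}\\
&\ge L_\nu(E)-\limsup_{k\to\infty}\frac{\Delta_\rho(w_k,E)}{n_k}.
\end{align*}
The measure $\nu$ does not depend on $\rho$, so $L_\nu(E)\le\Lambda_-(E)+\delta(E)$. Some ergodic component $\mu$ of $\nu$ satisfies $L_\mu(E)\le L_\nu(E)$.
\end{proof}

The maps $A:\Omega\to\SL$ that depend only on $\omega(-N)\ldots\omega(N)$ form the group $\SL^{p(2N+1)}$. We equip it with Haar measure.

\begin{theorem}\label{t:uniform}
Let $(\Omega,T)$ be a uniquely ergodic subshift of zero entropy.
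\begin{itemize}
\item[(a)] For all locally constant $f>0$ and $g$, the set of $E\in\RR$ for which $M^E$ is not uniform has Hausdorff dimension zero.
\item[(b)] For every $N$, almost every $A:\Omega\to\SL$ depending only on $\omega(-N)\ldots\omega(N)$ is uniform.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Let $\mu$ be the invariant measure. If $\delta(E)=0$, then (F2) and Proposition~\ref{p:lower} give $\Lambda_+(E)\le L_\mu(E)\le\Lambda_-(E)$. Now apply Theorem~\ref{t:technical}.

(b) After recoding, $A(\omega)=A_{\omega(0)}$ with $(A_a)_a\in\SL^{\cA}$. Let $S(x)=\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)$. Then
\[
S(z)S(y)S(x)=\begin{pmatrix}xyz-x-z&1-yz\\xy-1&-y\end{pmatrix}.
\]
This defines a diffeomorphism from $\{(x,y,z):y\ne0\}$ onto the set of matrices in $\SL$ with non-zero lower right entry, which has full measure. So it suffices to treat
\[
A_a=S(-v_{a,3})S(-v_{a,2})S(-v_{a,1})
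\]
for Lebesgue almost every $v\in\RR^{\cA\times\{1,2,3\}}$.

Replace every letter $a$ by the word $(a,1)(a,2)(a,3)$ and take all shifts. This gives a uniquely ergodic subshift $\Omega'$ of zero entropy. Let $M^E_v$ be the Jacobi cocycle over $\Omega'$ for $f=1$ and $g(\omega')=v_{\omega'(0)}$. Each $A(n,\omega)$ is of the form $M^0_v(3n,\omega')$, so $A$ is uniform whenever $M_v^0$ is. Moreover $M_v^E=M^0_{v-E\one}$, where $\one=(1,\dots,1)$. By (a), the Borel set of those $v$ for which $M_v^0$ is not uniform meets every line parallel to $\one$ in a null set. Fubini's theorem finishes the proof.
\end{proof}

\begin{Remark}[The exceptional set can be non-empty]\label{r:exception}
The following example uses the mechanism of Walters \cite{Wal}. Over the alphabet $\{1,2\}$ put
\[
u_0=21,\qquad v_0=1,\qquad u_{k+1}=u_k^{N_k}v_kv_k,\qquad v_{k+1}=u_k^{N_k}v_k,\qquad N_k=2^{k+1}.
\]
Both words of level $k+1$ contain $u_k$ and $v_k$, and both are powers of $u_k$ up to a proportion $2/N_k$ of their length. So the subshift they generate is strictly ergodic. It has zero entropy, since at every level it is built from two words whose lengths tend to infinity.

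Take $f(\omega)=\omega(0)$, $g=0$ and $E=0$. The one-step matrices are antidiagonal and $|v_k|$ is odd. So the product along $v_kv_k$ equals $-\mathrm{Id}$, and $\Lambda_-(0)=0$. It also follows that the product along $u_k$ has norm $2^{N_0\cdots N_{k-1}}$, while $|u_k|\le2\prod_{j<k}(N_j+2)\le CN_0\cdots N_{k-1}$. Hence $\Lambda_+(0)>0$, and $M^0$ is not uniform.
\end{Remark}

\section{Spectral theory of Jacobi operators associated to subshifts of zero entropy}\label{s:spectral}

This section contains the result on the measure of the spectrum and two classes of examples.

\bigskip

\begin{theorem}\label{t:spectrum}
Let $(\Omega,T)$ be a subshift of zero entropy, and let $f>0$ and $g$ be locally constant.
\begin{itemize}
\item[(a)] Outside a set of Hausdorff dimension zero, every $E\in\Sigma$ satisfies $L_\mu(E)=0$ for some ergodic measure $\mu$.
\item[(b)] Suppose that there are at most countably many ergodic measures, and that the $(f,g)$-periodic points form a null set for each of them. Then $|\Sigma|=0$.
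\item[(c)] Suppose that $\Omega$ is minimal with at most countably many ergodic measures, and that $(f,g)\circ T^n\ne(f,g)$ for all $n\ge1$. Then $\Sigma$ is a Cantor set of Lebesgue measure zero.
\end{itemize}
\end{theorem}

\begin{proof}
If $E\in\Sigma$, then $\Lambda_-(E)=0$ by (F3). So (a) follows from Proposition~\ref{p:lower} and Theorem~\ref{t:technical}. Part (b) follows from (a) and (F4).

In (c), minimality and continuity show that no point is $(f,g)$-periodic. Thus the compact set $\Sigma$ has measure zero by (b). By minimality, $\Sigma$ is the essential spectrum of each $H_\omega$. Since the eigenvalues of $H_\omega$ are simple, $\Sigma$ has no isolated points.
\end{proof}

\begin{Remark}
For a uniquely ergodic subshift of arbitrary entropy $h$, the same proof with $\alpha=1$ gives $L_\mu(E)\le33h$ for Lebesgue almost every $E\in\Sigma$.
\end{Remark}

\begin{coro}\label{c:linear}
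Let $(\Omega,T)$ be minimal with $\liminf p(n)/n<\infty$, and let $(f,g)\circ T^n\ne(f,g)$ for all $n\ge1$. Then $\Sigma$ is a Cantor set of Lebesgue measure zero.
\end{coro}

\begin{proof}
The entropy is zero. By a theorem of Boshernitzan \cite{Bos}, a minimal subshift with $\liminf p(n)/n<\infty$ has finitely many ergodic measures.
\end{proof}

Corollary~\ref{c:linear} covers all minimal subshifts satisfying (LSC) or Boshernitzan's condition. It also covers all Arnoux--Rauzy subshifts and the natural codings of all interval exchange transformations with Keane's condition, including those that are not uniquely ergodic.

\begin{coro}\label{c:step}
Let $R$ be a uniquely ergodic homeomorphism of a compact metric space $Y$, with zero topological entropy and invariant measure $m$. Let $V:Y\to\RR$ take finitely many values and be continuous at $m$-almost every point. Assume that there is no $n\ge1$ with $V\circ R^n=V$ almost everywhere. Then, for every $y\in Y$, the Schr\"odinger operator with potential $(V(R^ny))_{n\in\ZZ}$ has spectrum of Lebesgue measure zero.
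\end{coro}

\begin{proof}
Put $c(y)=(V(R^ny))_{n\in\ZZ}$. Let $\Gamma$ be the closure of the graph of $c$ in $Y\times V(Y)^\ZZ$, and let $\Omega$ be its projection to the second factor. Every invariant measure on $\Omega$ lifts to an $(R\times T)$-invariant measure on $\Gamma$, whose first marginal must be $m$. For $m$-almost every $y$, the orbit of $y$ consists of continuity points of $V$, and the fibre of $\Gamma$ over such a $y$ is $\{c(y)\}$. So $c_*m$ is the only invariant measure on $\Omega$.

As a factor of $m$, this measure has zero entropy. Hence $h=0$ by the variational principle. By ergodicity and the assumption on $V$, periodic sequences form a $c_*m$-null set. Apply Theorem~\ref{t:spectrum}(b) with $f=1$ and $g(\omega)=\omega(0)$.
\end{proof}

For a minimal translation of a torus of any dimension, and for the skew-shift with irrational frequency, all powers of $R$ are ergodic. In these cases the corollary applies to every finitely valued Riemann integrable $V$ that is not almost everywhere constant. No arithmetic condition on the frequencies is needed.

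\section{Minimal subshifts of almost linear complexity with spectrum of positive measure}\label{s:complexity}

We show that the complexity bound in Corollary~\ref{c:linear} is optimal, and that countability cannot be dropped from Theorem~\ref{t:spectrum}. The construction is that of \cite{ADZ}, refined in \cite{Zha}. The additional observation is that the number of words at each level can be fixed before their length.

\bigskip

\begin{theorem}\label{t:complexity}
Let $\gamma:\NN\to\RR$ satisfy $\gamma(n)/n\to\infty$. There is an aperiodic minimal subshift $\Omega\subset\{0,1\}^\ZZ$ with $p(n)\le\gamma(n)$ for all large $n$, such that $|\Sigma|>0$ for $f=1$ and $g(\omega)=\omega(0)$.
\end{theorem}

\begin{proof}
For a word $w$, let $M_w(E)$ be the transfer matrix along $w$, and put $\sigma(w)=\{E:|\tr M_w(E)|\le2\}$. We construct sets $\cV_k$ of $d_k$ words with lengths in $[\ell_k,2\ell_k]$, and we write $\Sigma_k=\bigcup_{w\in\cV_k}\sigma(w)$. We start with $\cV_0=\{0,1\}$ and $\ell_0=1$, so that $\Sigma_0=[-2,3]$.

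Given $\cV_k$, let $U_k$ be a concatenation of its $d_k$ words. For $w\in\cV_k$ and all but countably many $E\in\sigma(w)$, the matrix $M_w(E)$ has eigenvalues $e^{\pm i\theta}$ with $\theta/\pi$ irrational. Then $\tr(M_w^jM_{U_k})=a\cos j\theta+b\sin j\theta$ with real $a,b$. So there is an $m$, depending on $E$ and $w$, such that any $m$ consecutive positive integers include a $j$ with $E\in\sigma(U_kw^j)$. Choose $m_k$ so large that $m=m_k$ works for all $E\in\Sigma_k$ outside a set of measure $2^{-k}$, with a suitable $w$ for each $E$. Put
\[
\cV_{k+1}=\bigl\{U_kw^j:\ w\in\cV_k,\ \ \ell_{k+1}/|w|\le j<\ell_{k+1}/|w|+m_k\bigr\}.
\]
Whatever the value of $\ell_{k+1}$, we have $d_{k+1}\le d_km_k$ and $|\Sigma_k\setminus\Sigma_{k+1}|\le2^{-k}$. We now take $\ell_{k+1}$ so large that the following hold:
\begin{itemize}
\item the words of $\cV_{k+1}$ have length at most $2\ell_{k+1}$, and all exponents $j$ exceed $k$;
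\item $\gamma(n)\ge5(d_km_k)^3n$ for all $n\ge\ell_{k+1}$;
\item as in $\cV_k$, the proportion of ones is below $1/3$ in some word of $\cV_{k+1}$ and above $2/3$ in another.
\end{itemize}

Let $\Omega$ consist of the sequences all of whose finite subwords occur in words of $\bigcup_k\cV_k$. Every word of $\cV_{k+1}$ is a concatenation of words of $\cV_k$ and contains all of them. So $\Omega$ is minimal. It is aperiodic by the third condition.

Let $k\ge1$ and $\ell_k\le n\le\ell_{k+1}$. In a concatenation of words of $\cV_{k+1}$, a subword of length $n$ meets at most one of the initial blocks $U_k$. So it either lies in a power of some $w\in\cV_k$, or it meets $U_k$ in $\cdots ww\,U_k\,w'w'\cdots$ for some $w,w'\in\cV_k$. Therefore
\[
p(n)\le2d_k\ell_k+d_k^2(n+2d_k\ell_k)\le5d_k^3n\le\gamma(n).
\]

Finally, let $E\in\sigma(w)$ with $w\in\cV_k$. The word $w^{k+1}$ occurs in $\Omega$. Restricting a Bloch solution of the periodic problem to this occurrence shows that $\operatorname{dist}(E,\Sigma)\le2/\sqrt{k+1}$. Hence $\Sigma\supset\bigcap_k\Sigma_k$, and this intersection has measure at least $5-2$.
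\end{proof}

If $\gamma$ is subexponential, these subshifts have zero entropy. By Theorem~\ref{t:spectrum} they then carry uncountably many ergodic measures.

\section{Strictly ergodic subshifts of small entropy with spectrum of positive measure}\label{s:entropy}

This last section shows that zero entropy cannot be relaxed to any positive bound in Theorem~\ref{t:uniform}(a) or Theorem~\ref{t:spectrum}. We combine a hierarchical construction in the spirit of Grillenberger \cite{Gri} with the transversality method known from Bernoulli convolutions \cite{PS}.

\bigskip

\begin{theorem}\label{t:entropy}
For every $\varepsilon>0$ there are a strictly ergodic subshift with $0<h<\varepsilon$ and an injective function $v$ on its alphabet such that $|\Sigma|>0$ for $f=1$ and $g(\omega)=v_{\omega(0)}$. Moreover, $M^E$ is not uniform for almost every $E\in\Sigma$.
\end{theorem}

Put $m=200^2$ and $\cA=\{0,1,\dots,m\}$. The parameter $v=(v_0,\dots,v_m)$ will range over the cube $Q=[0,1]\times[5,6]^m$, with the maximum norm. We write $\Sigma_v$ for the spectrum belonging to $v$. The letter $0$ plays the role of a potential well and the other letters are barriers. The main work is the following statement.

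\begin{prop}\label{p:parameter}
There is a strictly ergodic subshift over $\cA$, of positive entropy, such that $0\in\Sigma_v$ for all $v$ in a compact subset of $Q$ of positive measure.
\end{prop}

For a letter $a$ let $\Psi_a(v,x)=1/(v_a-x)$. For a word $w=a_1\ldots a_n$ let $\Psi_w=\Psi_{a_1}\circ\dots\circ\Psi_{a_n}$, where we compose M\"obius maps in $x$. Suppose that $u$ solves $u(j+1)+u(j-1)+v_{a_j}u(j)=0$ for $1\le j\le n$, and that $x=-u(n+1)/u(n)$. Then
\begin{equation}\label{e:moebius}
\Psi_w(v,x)=-\frac{u(1)}{u(0)},\qquad\partial_x\Psi_w(v,x)=\frac{u(n)^2}{u(0)^2}.
\end{equation}
Each $\Psi_a$ is given by a matrix in $\SL$ of norm at most $7$. So, away from poles,
\begin{equation}\label{e:slope}
\partial_x\Psi_w(v,x)\ge\tfrac12\,49^{-|w|}\ge100^{-|w|}\qquad(v\in Q,\ x\in[0,1],\ |w|\ge1).
\end{equation}

We call a word $w$ \emph{regular} on a compact set $K\subset Q$ if, for all $v,v'\in K$ and $x\in[0,1]$,
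\[
0\le\Psi_w(v,x)\le\tfrac13,\qquad\partial_x\Psi_w(v,x)\le\tfrac18,\qquad|\Psi_w(v,x)-\Psi_w(v',x)|\le\tfrac18\|v-v'\| .
\]
The letters $1,\dots,m$ are regular on $Q$. For a concatenation $w$ of regular words, $\Psi_w$ is Lipschitz in $v$ with constant $\frac18+\frac1{64}+\dots=\frac17$. The next lemma allows us to insert arbitrary words, including words with wells.

\begin{lemma}\label{l:padding}
Let $z=az'$, where $a\in\{1,\dots,m\}$ and $z'$ is a possibly empty concatenation of words regular on $K$. Let $F$ be any word and let $\eta>0$. Then there is a compact set $K'\subset K$ with $|K\setminus K'|<\eta$ such that $z^BFz^B$ is regular on $K'$ for all large $B$.
\end{lemma}

\begin{proof}
For $v\in K$, the map $\Psi_z(v,\cdot)$ contracts $[0,1]$ into $[\frac16,\frac14]$. So it is hyperbolic, with an attracting fixed point $\xi(v)\in[\frac16,\frac14]$ and a repelling fixed point $\xi'(v)\notin[0,1]$. We have $\xi(v)=1/(v_a-X(v))$, where $X(v)=\lim_B\Psi_{z'z^B}(v,0)\in[0,1]$ is $\frac17$-Lipschitz on $K$. Hence $\xi$ is Lipschitz on $K$ with constant $\frac1{16}\cdot\frac87=\frac1{14}$.

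Consider the closed set of those $v\in K$ for which $\Psi_F(v,\xi(v))=\xi'(v)$. By \eqref{e:moebius}, for such $v$ the operator with potential given by $\cdots zzFzz\cdots$ has an exponentially decaying solution at energy $0$. Replacing $v$ by $v+t\one$ adds $t$ to this operator, and it has only countably many eigenvalues. So the set is null by Fubini's theorem. Choose a compact $K'\subset K$ disjoint from it, with $|K\setminus K'|<\eta$.

The two fixed points and the multiplier of $\Psi_z$ extend holomorphically in $v$ to a neighbourhood of $K'$. By the choice of $K'$, we get $\Psi_{z^BFz^B}(v,x)\to\xi(v)$ as $B\to\infty$, uniformly on a complex neighbourhood of $K'\times[0,1]$. By Cauchy's estimates the convergence holds in the Lipschitz norm on $K'\times[0,1]$. As $\frac1{14}<\frac18$ and $\frac16\le\xi\le\frac14$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:parameter}]
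\textit{Step 1: The words.}
We construct words $G_k$, compact sets $K_k$, and sets $\cO_k$ of words of a common length $n_k$. The letters $1,\dots,m$ and the words $G_0,G_1,\dots$ are called \emph{atoms}. With $\theta_k=\frac12+2^{-k-1}$, the following will hold for every $k$.
\begin{itemize}
\item[(i)] The words of $\cO_k$ come with factorizations into letter atoms and $G_0,\dots,G_{k-1}$, in which the first and last atoms are letters. The atoms $G_i$ occupy the same positions in all words of $\cO_k$.
\item[(ii)] The words $G_0,\dots,G_{k-1}$ and their reversals are regular on $K_k$.
\item[(iii)] $\#\cO_k\ge m^{\theta_kn_k}$.
\end{itemize}

Start with $\cO_0=\{1,\dots,m\}$ and $K_0=Q$. Given $\cO_k$, pick $z_k\in\cO_k$, and let $F_k$ be a concatenation of all the words $z_k0u$ with $u\in\cO_k$. Apply Lemma~\ref{l:padding} to $z_k,F_k$ and to their reversals. This gives $B\ge1$ and a compact $K_{k+1}\subset K_k$ with $|K_k\setminus K_{k+1}|\le2^{-k-1}/1000$, such that $G_k=z_k^BF_kz_k^B$ and its reversal are regular on $K_{k+1}$.

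Let $Y_k$ be the set of concatenations of $N_k$ words from $\cO_k$ whose empirical distribution on $\cO_k$ is within $\ell^1$-distance $1/(k+1)$ of the uniform distribution. Put
\[
\cO_{k+1}=\{yG_kz_k:y\in Y_k\}.
\]
By the law of large numbers we can take $N_k$ so large that
\[
\#Y_k\ge(1-2^{-k-2})(\#\cO_k)^{N_k},\qquad|G_kz_k|\le N_k/(k+1),
\]
and (iii) holds for $k+1$. Properties (i) and (ii) are inherited. The set $K=\bigcap_kK_k$ satisfies $|Q\setminus K|\le1/1000$.

\smallskip

\textit{Step 2: The subshift.}
Let $\Omega$ consist of the sequences all of whose finite subwords occur in words of $\bigcup_k\cO_k$. For $l>k$, each word of $\cO_l$ is a concatenation of words of $\cO_k$, with at most one extra letter $0$ between consecutive ones. Each word of $\cO_{k+1}$ contains all words of $\cO_k$. So $\Omega$ is minimal.

Fix a word $w$. Its frequency in any word of $\cO_{k+1}$ differs by $O(1/(k+1)+|w|/n_k)$ from its mean frequency in the words of $\cO_k$. The same then holds for all sufficiently long words of $\Omega$. Thus frequencies exist uniformly, and $\Omega$ is uniquely ergodic. By (iii), $h\ge\frac12\log m$.

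Let $\cO_\infty$ be the compact set of one-sided sequences $\omega=\omega(1)\omega(2)\ldots$ whose prefix of length $n_k$ lies in $\cO_k$ for every $k$. Since $z_k$ is a suffix of $z_{k+1}$, the words $z_k$ converge to a left-infinite sequence $\zeta$. By the choice of the $F_k$, we have $\zeta0\omega\in\Omega$ for all $\omega\in\cO_\infty$.

Let $\PP_k[w]$ be the proportion of words in $\cO_k$ with prefix $w$. We claim that
\[
\PP_k[w]\le m^{-\theta_k|w|}\prod_{i<k}(1-2^{-i-2})^{-1}\qquad(|w|\le n_k).
\]
This is clear for $k=0$. In the step from $k$ to $k+1$, suppose first that $|w|\le N_kn_k$. Write $w$ as $j$ blocks of length $n_k$ followed by a shorter word $w'$. Then
\[
\PP_{k+1}[w]\le(1-2^{-k-2})^{-1}(\#\cO_k)^{-j}\,\PP_k[w'],
\]
and (iii) applies. If $|w|>N_kn_k$, then $\PP_{k+1}[w]\le1/\#\cO_{k+1}$, and (iii) applies again. This proves the claim. Passing to a weak limit point, we obtain a probability measure $\PP$ on $\cO_\infty$ whose cylinder sets satisfy
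\begin{equation}\label{e:cylinder}
\PP[w]\le2m^{-|w|/2}=2\cdot200^{-|w|}.
\end{equation}

\smallskip

\textit{Step 3: Parameters with $0$ in the spectrum.}
If $G$ is one of the words $G_k$ or its reversal, we extend $\Psi_G$ from $K\times[0,1]$ to $Q\times[0,1]$ by McShane's formula
\[
\widetilde\Psi_G(v,x)=\min_{v'\in K}\bigl(\Psi_G(v',x)+\tfrac18\|v-v'\|\bigr).
\]
For the letters $1,\dots,m$ we put $\widetilde\Psi_a=\Psi_a$. For every atom or reversed atom $a$, the function $\widetilde\Psi_a$ agrees with $\Psi_a$ for $v\in K$, takes values in $[0,\frac12]$, and is $\frac18$-Lipschitz in $v$. By \eqref{e:slope}, its difference quotients in $x$ lie in $[100^{-|a|},\frac18]$.

For $\omega\in\cO_\infty$ with atoms $a_1,a_2,\dots$, put
\[
X_\omega(v)=\lim_{j\to\infty}\widetilde\Psi_{a_1}\circ\dots\circ\widetilde\Psi_{a_j}(v,0).
\]
Define $X_-$ in the same way from the reversal of $\zeta$. These are $\frac17$-Lipschitz functions from $Q$ to $[0,\frac12]$, and $X_\omega$ depends continuously on $\omega$. Write $v=(t,y)$ with $y=(v_1,\dots,v_m)\in[5,6]^m$. By the contraction principle, the equation
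\[
t=X_\omega(t,y)+X_-(t,y)
\]
has a unique solution $t=\tau_\omega(y)\in[0,1]$. It is $\frac27$-Lipschitz in $y$ and continuous in $\omega$. So the set
\[
\Gamma=\{(\tau_\omega(y),y):\omega\in\cO_\infty,\ y\in[5,6]^m\}
\]
is compact.

Let $v=(\tau_\omega(y),y)\in\Gamma\cap K$, and consider $\zeta0\omega$ with the distinguished letter $0$ at the origin. The values $u(0)=1$, $u(1)=-X_\omega(v)$ and $u(-1)=-X_-(v)$ satisfy the equation for energy $0$ at the origin, so they extend to a solution $u$. If the $j$-th atom of $\omega$ ends at $n$, then \eqref{e:moebius} gives $|u(n+1)|\le|u(n)|\le8^{-j/2}$. The same holds on the left. Truncating $u$ at the ends of atoms therefore yields approximate eigenfunctions. Hence $0\in\Sigma_v$ for all $v\in\Gamma\cap K$.

\smallskip

\textit{Step 4: The measure of $\Gamma$.}
Let $\omega\ne\omega'$ in $\cO_\infty$ have a maximal common prefix of length $n$. By (i), this prefix consists of whole atoms and is followed by two different letter atoms $a$ and $b$. Let $X$ and $X'$ be the $\frac17$-Lipschitz functions defined by the remaining atoms of $\omega$ and $\omega'$. Then
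\begin{align*}
|X_\omega(v)-X_{\omega'}(v)|&\ge100^{-n}\Bigl|\frac1{v_a-X(v)}-\frac1{v_b-X'(v)}\Bigr|\\
&\ge\frac{100^{-n}}{36}\,|v_a-v_b-X(v)+X'(v)| .
\end{align*}
Suppose that $|\tau_\omega(y)-\tau_{\omega'}(y)|\le r$, and put $v=(\tau_\omega(y),y)$. The equations defining $\tau_\omega$ and $\tau_{\omega'}$ give $|X_\omega(v)-X_{\omega'}(v)|\le r+\frac27r\le2r$. Consequently
\[
|v_a-v_b-X(v)+X'(v)|\le72\cdot100^nr .
\]
The map $y\mapsto(\tau_\omega(y),y)$ is $1$-Lipschitz. So the expression inside the absolute value increases in $v_a$ with slope at least $\frac57$. Therefore
\[
\bigl|\{y:|\tau_\omega(y)-\tau_{\omega'}(y)|\le r\}\bigr|\le202\cdot100^nr .
\]
By \eqref{e:cylinder}, two independent $\PP$-distributed sequences share a prefix of length $n$ with probability at most $2\cdot200^{-n}$. Summing over $n\ge0$ gives
\begin{equation}\label{e:second}
\int(\PP\times\PP)\{(\omega,\omega'):|\tau_\omega(y)-\tau_{\omega'}(y)|\le r\}\,dy\le808\,r .
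\end{equation}

Let $c_r(y)$ be the number of intervals $[jr,(j+1)r)$ that meet the fibre $\Gamma_y=\{t:(t,y)\in\Gamma\}$. By the Cauchy--Schwarz inequality, the integrand in \eqref{e:second} is at least $1/c_r(y)$. Jensen's inequality then gives $\int rc_r(y)\,dy\ge1/808$. Now $rc_r(y)$ is at most the measure of the $r$-neighbourhood of the compact set $\Gamma_y$. Letting $r\to0$ we obtain $|\Gamma|\ge1/808$. Thus $|\Gamma\cap K|\ge\frac1{808}-\frac1{1000}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
Let $\Omega$ and the compact set $\Gamma\cap K$ be as above. Insert $N-1$ copies of a new letter, with potential value $0$, after every letter, and take all shifts. The resulting subshift $\Omega_N$ is strictly ergodic. Its entropy is that of $\Omega$ divided by $N$, so it lies in $(0,\varepsilon)$ for large $N$.

Let $E=2\cos\kappa$ with $0<\kappa<\pi/N$. Any $U\in\ell^2(\ZZ)$ extends to $u\in\ell^2(\ZZ)$ by
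\[
u(jN+i)=\frac{U(j)\sin((N-i)\kappa)+U(j+1)\sin(i\kappa)}{\sin N\kappa}\qquad(0\le i\le N).
\]
Let $H$ be the operator for the sequence in $\Omega_N$ that has $\omega(j)$ at the site $jN$, with potential values $v\in\RR^{m+1}$. Then $(H-E)u$ vanishes at the inserted sites, and
\[
\frac{\sin N\kappa}{\sin\kappa}\,((H-E)u)(jN)=U(j+1)+U(j-1)+\Bigl(\frac{\sin N\kappa}{\sin\kappa}\,v_{\omega(j)}-2\cos N\kappa\Bigr)U(j).
\]
Since $\|u\|\ge\|U\|$, the energy $E$ belongs to the spectrum over $\Omega_N$ whenever
\[
\frac{\sin N\kappa}{\sin\kappa}\,v-2\cos(N\kappa)\,\one\in\Gamma\cap K .
\]
For each $\kappa$, this holds for a set of $v$ of positive measure. By Fubini's theorem, there is a set of $v$ of positive measure for each of which it holds for a set of $\kappa$ of positive measure. Choose such a $v$ with distinct non-zero coordinates. Then the potential is injective on the alphabet of $\Omega_N$, and $|\Sigma|>0$.

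The potentials are aperiodic, so (F4) shows that the Lyapunov exponent, and hence $\Lambda_+$, is positive almost everywhere. On the other hand, $\Lambda_-=0$ on $\Sigma$ by (F3). Thus $M^E$ is not uniform for almost every $E\in\Sigma$.
\end{proof}

\end{document}
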